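\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pt}{pt}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{classification*}{Classification theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Nichols algebras in braided fusion categories]{A classification of Nichols algebras of rank at least five in braided fusion categories}
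\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over the complex numbers we classify the braid-indecomposable tuples of at least five simple objects of an arbitrary braided fusion category whose Nichols algebra is finite. This covers the Yetter-Drinfeld modules over all semisimple Hopf and quasi-Hopf algebras. Up to folding and reflections, such tuples arise by semisimplification from parabolic subalgebras of small quantum groups of types $A$, $B$, $D$ and $E$. The proof extracts Hecke and Birman-Murakami-Wenzl algebras from the root system, with no assumption on the fusion rules.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $H$ be a semisimple complex Hopf algebra. To classify the finite-dimensional Hopf algebras with coradical $H$ by the lifting method \cite{AS}, one first has to find the Yetter-Drinfeld modules $V$ over $H$ whose Nichols algebra $\NA(V)$ is finite-dimensional. These modules form a braided fusion category, and the problem makes sense in every such category. The number $\theta$ of simple summands of $V$ is called the rank.

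For abelian groups the problem was solved by Heckenberger \cite{H09}. For non-abelian groups and $\theta\ge2$ it was solved by Heckenberger and Vendramin \cite{HV1,HV2}. In characteristic zero and large rank their examples are the foldings constructed by Lentner \cite{Len}. More recent work treats rank one over solvable groups \cite{AHV}, rank two over groups with a $3$-cocycle \cite{Li1}, and individual semisimple Hopf algebras, see for instance \cite{WWH}. All of these results start from an explicit description of the simple objects. For a general semisimple Hopf algebra no such description is known.

\medskip
We solve the problem in every braided fusion category, provided that $\theta\ge5$. Two notions are needed to state the result.

\medskip
\noindent\emph{Unfolding.} A tuple of simple objects may be glued from a longer tuple by a finite group of symmetries. De-equivariantization undoes this. The tuples which cannot be unfolded are called \emph{split}, see Definition~\ref{def:split}.

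\medskip
\noindent\emph{Skeletons.} A skeleton of finite type is a Dynkin diagram of type $A$, $B$, $D$ or $E$ with black and white vertices, together with a root of unity $q$. The black vertices define a Levi subalgebra of a small quantum group, and each white vertex defines a module over it. A tuple has this skeleton if it is the image of these modules, taken modulo negligible morphisms, under a braided tensor functor. See Definition~\ref{def:skeleton}. We borrow the word from \cite{HV1}, where it denotes different diagrams with the same purpose.

\begin{classification*}
Let $M=(M_1,\dots,M_\theta)$, $\theta\ge5$, be a split braid-indecomposable tuple of simple objects of a braided fusion category over $\C$. Then $\NA(M_1\oplus\cdots\oplus M_\theta)$ is finite if and only if $M$ is obtained by reflections from a tuple with a skeleton of finite type.
\end{classification*}

Arbitrary tuples reduce to split ones, see Corollary~\ref{cor:general}. Table~\ref{tab} lists the skeletons which the proof produces. There $\ell$ is the order of $q^2$, $U_a$ is the vector representation of quantum $\mathfrak{gl}(n_a)$ with $1\le n_a<\ell$, and $Y$ is the vector representation of quantum $\mathfrak{so}(n_0)$ with $n_0\ge3$. Juxtaposition denotes the outer tensor product. In the first four rows the first $\theta-1$ modules are $U_1U_2^*,\dots,U_{\theta-1}U_\theta^*$.

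\begin{table}[ht]
\caption{Skeletons of rank at least five.}\label{tab}
\begin{tabular}{|l|l|l|}
\hline
root system of $M$ & Dynkin diagram & last module\\
\hline
$A_\theta$ & $A$ & $U_\theta U_{\theta+1}^*$\\
$B_\theta$ & $B$ or $D$ & $U_\theta Y$\\
$D_\theta^K$, $K\neq\emptyset$ (including $C_\theta$) & $D$ & $\Lambda^2U_\theta$, \ $n_\theta\ge2$\\
$D_\theta$ & $D$ & $U_{\theta-1}U_\theta$, \ $n_{\theta-1}=n_\theta=1$\\
sporadic & $D$ or $E$ & see Section~\ref{sec:E}\\
\hline
\end{tabular}
\end{table}

Thus, from rank five on, the Cartan-Killing list accounts for everything, including the super, modular and unidentified families of diagonal type. For a semisimple Hopf or quasi-Hopf algebra it follows that every example unfolds to diagonal type unless $\ell\in\{4,6\}$. For Hopf algebras of odd dimension there is no exception, see Corollary~\ref{cor:Hopf}. Over quasi-Hopf algebras both exceptional values occur in every rank. We make no claim for $\theta\le4$ or in positive characteristic.

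The Nichols algebras attached to parabolic subalgebras are due to Rosso \cite{Ros} and to Cuntz and Lentner \cite{CL}. Their semisimplifications were considered by Creutzig and Lentner \cite{CrL}, and Kannan \cite{Kan} used an analogous construction for modular Lie superalgebras. Our contribution is that there is nothing else. Recognizing a tensor category by its Hecke or Birman-Murakami-Wenzl (BMW) algebras is an idea of Kazhdan and Wenzl \cite{KW} and Tuba and Wenzl \cite{TW}, who assume the fusion rules. Here the fusion rules are unknown, and the $U_a$ need not exist in the given category. We construct the algebras $U_a\ot U_a^*$ instead, using only that certain root objects centralize each other. The two deep results we rely on are the classification of finite Weyl groupoids \cite{CH,CL} and Godfard's semisimplicity theorem \cite{God}. The classifications in \cite{H09,HV1,HV2} are not used.

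\medskip
Section~\ref{sec:pre} recalls root systems, and Section~\ref{sec:main} states the results. In Section~\ref{sec:dec} we factorize the braidings of root objects, and in Section~\ref{sec:tow} we study the factors. Sections~\ref{sec:AB}--\ref{sec:E} treat the possible root systems, and Section~\ref{sec:end} completes the proofs.

\section{Preliminaries}\label{sec:pre}

\subsection{Braided fusion categories}
We work over $\C$ and refer to \cite{EGNO} for tensor categories. Let $\cC$ be a braided fusion category. The monodromy $t_{V,W}=c_{W,V}c_{V,W}$ has finite order by Vafa's theorem, and hence is diagonalizable. We say that $V$ \textbf{centralizes} $W$ if $t_{V,W}=1$, and that $V$ is \textbf{transparent} if it centralizes all objects. The objects centralizing a given family are closed under tensor products, duals and subobjects.

Suppose that $\cC$ is ribbon. Then simple objects $V$ have dimension $d(V)\ne0$, and nilpotent endomorphisms have trace zero. For an endomorphism $f$ of a product $V_1\ot\cdots\ot V_m$ of simple objects let $\tau(f)=\tr(f)/\prod_k d(V_k)$, and let $\pt(f)$ be the partial trace over $V_m$ divided by $d(V_m)$. One has
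\begin{equation}\label{eq:dim}
d(V)^{-2}=\tau(c_{V,V})\,\tau(c_{V,V}^{-1}),\qquad \tau(t_{V,W}^{\pm1})=\tau(t_{V,W^*}^{\mp1}).
\end{equation}

The algebra $E(V)=V\ot V^*$ acts on $V$. An algebra $A$ which acts on $V'$ acts on $V\ot V'$ by means of $c_{A,V}$. If $A$ acts on both factors, we denote the two actions by $a_1$ and $a_2$. A formula like $fa_1=a_2f$ means that $f$ carries the first action to the second. The following standard facts hold for simple objects.
\begin{enumerate}
\item[(E1)] The braided tensor product of the algebras $E(V_k)$ is $E(\bigotimes_k V_k)$, so $\End(\bigotimes_k V_k)=\Hom(\one,\bigotimes_k E(V_k))$. Here $\pt$ is given by applying to the last factor the unique morphism $\nu\colon E(V_m)\to\one$ which sends $1$ to $1$.
\item[(E2)] The braiding $c_{V,V'}$ respects every action on the factor $V$. It respects the action of an algebra on the factor $V'$ if this algebra centralizes $V$.
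\item[(E3)] An endomorphism of $V\ot V'$ which commutes with the action of $E(V)$ is a scalar.
\end{enumerate}

\subsection{Root systems}
Let $M=(M_1,\dots,M_\theta)$ be a tuple of simple objects. The Nichols algebra $\NA(M)$ of $\bigoplus_i M_i$ is the sum of the images of the braided symmetrizers. It is $\Z^\theta$-graded with $\deg M_i=\alpha_i$. We call it \textbf{finite} if it vanishes in large degrees. The tuple is \textbf{braid-indecomposable} if it cannot be divided into two non-empty parts which centralize each other.

For objects $V,W$ let $X_0=W$. By the braid identity of \cite[Thm.\,1.1]{HS10}, the object $X_m\simeq(\ad V)^m(W)$ is the image of an endomorphism $\varphi_m$ of $V\ot X_{m-1}$. Writing $\varphi_m=\iota_m\pi_m$ for its factorization through $X_m$, one has
\begin{equation}\label{eq:phi}
\varphi_1=1-t_{V,W},\qquad \varphi_{m+1}=1-t_{V,X_m}+(1\ot\pi_m)(c_{V,V}\ot1)(1\ot\iota_m).
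\end{equation}

Suppose that $\NA(M)$ is finite. The \textbf{reflection} $R_i(M)$ consists of $M_i^*$, in degree $-\alpha_i$, and of the last non-zero $(\ad M_i)^m(M_j)$ for each $j\ne i$. It is a tuple of simple objects, and there is a graded object $K$ with
\begin{equation}\label{eq:refl}
\NA(M)\simeq K\ot\NA(M_i),\qquad \NA(R_i(M))\simeq K\ot\NA(M_i^*).
\end{equation}
This is due to \cite{AHS}. The proof in \cite[Chs.\,12, 13]{HS20} is categorical, see also \cite{Li2}, and we recall it. One has $\NA(M)=K\#\NA(M_i)$, where $K$ is the Nichols algebra of the sum of the Yetter-Drinfeld modules $(\ad\NA(M_i))(M_j)$ over $\NA(M_i)$. A graded Yetter-Drinfeld module is irreducible exactly when its lowest component is simple, generates it and cogenerates it. So these modules are irreducible. The braided equivalence of \cite{BLS} turns them into irreducible Yetter-Drinfeld modules over $\NA(M_i^*)$, with the same underlying objects and with top and bottom exchanged. Hence the new smash product is generated and cogenerated by $R_i(M)$.

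\begin{pro}\label{pro:roots}
Suppose that $\NA(M)$ is finite. There are a finite set $\Delta=-\Delta$ of primitive vectors in $\Z^\theta$ and simple objects $V_\beta$, $\beta\in\Delta$, with $V_{\alpha_i}=M_i$ and $V_{-\beta}\simeq V_\beta^*$, such that the following hold.
\begin{enumerate}
\item The roots which are positive on a generic linear form are non-negative combinations of a basis $\beta_1,\dots,\beta_\theta\in\Delta$ of $\Z^\theta$, called a \textbf{base}. The tuple $(V_{\beta_i})$ is obtained from $M$ by reflections.
\item The Nichols algebra of this tuple is isomorphic to $\bigotimes_{\beta>0}\NA(V_\beta)$ as a graded object.
\item Let $\gamma$ have coefficient one at $\beta_j$. The component of degree $\gamma$ of $(\ad\NA(\bigoplus_{i\ne j}V_{\beta_i}))(V_{\beta_j})$ is $V_\gamma$ if $\gamma\in\Delta$, and zero otherwise.
\end{enumerate}
\end{pro}

\begin{proof}
The graded class of $\NA(M)$ is a polynomial with constant term $1$ over the commutative Grothendieck ring. It is uniquely a product of power series with constant term $1$, one for each rational ray. By \eqref{eq:refl}, $R_i$ replaces the factor $[\NA(M_i)]$ by the factor $[\NA(M_i^*)]$ on the opposite ray and preserves the others. It translates the Newton polytope by a negative multiple of $\alpha_i$, and the origin is a vertex before and after.

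Given a generic linear form, reflect as long as some entry has negative degree. The origin then moves monotonically through the vertices of a fixed polytope, so the process stops. If the form is negative on all $\alpha_i$, then all rays have been reversed at the end. Hence there are finitely many non-trivial factors, each of the form $[\NA(V_\beta)]$. This gives (1) and (2). For (3), divide by the class of $\NA(\bigoplus_{i\ne j}V_{\beta_i})$ and compare the terms of degree one in $\beta_j$.
\end{proof}

In particular, the objects of two members of a base centralize each other unless their sum is a root. By (1), $\Delta$ defines a crystallographic arrangement. It is irreducible if $M$ is braid-indecomposable.

\begin{thm}[\cite{CH,CL}]\label{thm:CH}
The root set of an irreducible crystallographic arrangement of rank $\theta\ge5$ is $A_\theta$, or $B_\theta$, or
\[D_\theta^K=\{\pm\ep_a\pm\ep_b:a\ne b\}\cup\{\pm2\ep_a:a\in K\},\qquad K\subseteq\{1,\dots,\theta\},\]
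or it is \textbf{sporadic}. In the last case it consists of the primitive vectors among the images of the roots of $E_r$ modulo a set $J$ of $r-\theta$ simple roots.
\end{thm}

We number $E_r$ as Bourbaki does, so $1,3,4,\dots,r$ is a chain and $2$ is attached to $4$. Up to conjugation by the Weyl group, $J$ is one of
\begin{equation}\label{eq:J}
\begin{aligned}
E_6:&\quad\emptyset,\ \{6\};\qquad\qquad E_7:\quad\emptyset,\ \{7\},\ \{6,7\},\ \{5,7\};\\
E_8:&\quad\emptyset,\ \{8\},\ \{7,8\},\ \{6,8\},\ \{6,7,8\},\ \{5,7,8\},\ \{1,6,8\}.
\end{aligned}
\end{equation}

\section{Main results}\label{sec:main}

\subsection{Unfolding}\label{sub:unf}

\begin{defn}\label{def:split}
A tuple $M$ is \textbf{split} if, for each $i$, the only simple subobject of $E(M_i)$ which centralizes all $M_j$ is $\one$.
\end{defn}

Let $M$ be braid-indecomposable, and assume that it generates $\cC$. Let $\operatorname{Rep}G$ be the largest Tannakian subcategory of transparent objects, and let $\cC\to\cC_G$ be the de-equivariantization. This is a faithful braided tensor functor, and the transparent objects of $\cC_G$ form the category of vector spaces or of super vector spaces \cite[\S4]{DGNO}. In the second case tensoring with the odd line fixes no simple object \cite[Prop.\,2.6]{ENO2}. So $\cC_G$ has the property:
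\begin{itemize}
\item[(S)] For every simple $V$, the only transparent simple subobject of $E(V)$ is $\one$.
\end{itemize}
The \textbf{unfolding} of $M$ is the tuple of all simple summands, with multiplicities, of the images of the $M_i$ in $\cC_G$. If $M$ is split, these images are simple.

The group $G$ permutes the isomorphism classes of summands of each $M_i$ transitively. Hence every braid-indecomposable component of the unfolding contains a summand of each $M_i$, and has rank at least $\theta$. Different components centralize each other. So each component is split by (S), and the image of $\NA(M)$ is the tensor product of their Nichols algebras.

\subsection{Skeletons}
Let $\Gamma$ be a simply-laced tree or a Dynkin diagram of type $B$, with $(\alpha,\alpha)=2$ for long simple roots. Let $J$ be a set of \textbf{black} vertices which spans a subdiagram of finite type. The other vertices are \textbf{white}. Let $q$ be a root of unity such that $q^2$ has order $\ell\ge2$. We write
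\[z=q-q^{-1},\qquad [k]=(q^k-q^{-k})/z.\]
Consider vectors $x_i$, $i\in\Gamma$, with the diagonal braiding $q^{(\alpha_i,\alpha_j)}$. For $P\subseteq\Gamma$ let $\fu_P$ be the Nichols algebra generated by the $x_i$, $i\in P$. For a white vertex $i$ let $N_i=(\ad\fu_J)(x_i)$. This is the simple module of lowest weight $\alpha_i$ over the small quantum group of the Levi subalgebra defined by $J$. The finite-dimensional weight modules over this quantum group form a ribbon category, and by \cite{Ros,CL} the tuple $N=(N_i)$ satisfies
\begin{equation}\label{eq:parabolic}
\fu_\Gamma\simeq\NA(N)\#\fu_J.
\end{equation}
The $N_i$ which we meet are outer products of minuscule and vector representations.

Framed oriented tangles colored by the white vertices act on tensor products of the $N_i$ and $N_i^*$. A linear combination $x$ of tangles is \textbf{negligible} for $N$ if $\tr(xy)=0$ for all tangles $y$. Let $\cT(\Gamma,J,q)$ be the linear category of tangles modulo negligible combinations, with direct sums and summands adjoined. We denote its generators by $N_i$ again.

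\begin{defn}\label{def:skeleton}
The triple $(\Gamma,J,q)$ is a \textbf{skeleton} if all $d(N_i)$ are non-zero. It is of \textbf{finite type} if $\Gamma$ is a Dynkin diagram of type $A$, $B$, $D$ or $E$. A tuple $M$ in $\cC$ \textbf{has this skeleton} if there is a braided tensor functor $\cT(\Gamma,J,q)\to\cC$ which sends $N$ to $M$.
\end{defn}

The functor is not required to be pivotal, so $d(M_i)$ and $d(N_i)$ may differ by a sign.

\begin{thm}\label{thm:main}
Let $M$ be a split braid-indecomposable tuple of $\theta\ge5$ simple objects of a braided fusion category over $\C$. The following are equivalent:
\begin{enumerate}
\item $\NA(M)$ is finite.
\item $M$ is obtained by reflections from a tuple with a skeleton of finite type.
\end{enumerate}
The skeleton in (2) can be chosen as in Table~\ref{tab}.
\end{thm}

By Subsection~\ref{sub:unf} this settles the general case.

\begin{cor}\label{cor:general}
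Let $M$ be a braid-indecomposable tuple of rank $\theta\ge5$. Then $\NA(M)$ is finite if and only if every component of its unfolding satisfies Theorem~\ref{thm:main}(2).
\end{cor}

\begin{cor}\label{cor:Hopf}
Let $H$ be a semisimple complex Hopf or quasi-Hopf algebra. Let $M$ be a braid-indecomposable tuple of $\theta\ge5$ simple Yetter-Drinfeld modules over $H$ with $\dim\NA(M)<\infty$. Then every component of the unfolding of $M$ consists of invertible objects, and so is of diagonal type, or else it has up to reflections a skeleton with $\ell\in\{4,6\}$. If $H$ is a Hopf algebra of odd dimension, the first alternative holds.
\end{cor}

\subsection{The $A$ series}
For $1\le n<\ell$ let $\cS_n$ be the semisimplified category of tilting modules of quantum $\mathfrak{gl}(n)$. Let $L_n^\lambda$ be its simple object of highest weight $\lambda$. The weight lattice of the center can be replaced by a finite quotient, so the tuples built from the $U_a$ in Table~\ref{tab} do occur in braided fusion categories. For the categories generated by $Y$ see \cite{W90,BB}.

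\begin{pro}\label{pro:dim}
Let $M$ have the skeleton in the first row of Table~\ref{tab}. Then $\NA(M)$ is the image of $\bigotimes_{a<b}\NA(U_aU_b^*)$, and
\[\NA(U_aU_b^*)\simeq\bigoplus_\lambda L_{n_a}^\lambda\boxtimes(L_{n_b}^\lambda)^*.\]
Here $\lambda$ runs over the partitions with at most $\min(n_a,n_b)$ rows and at most $\ell-\max(n_a,n_b)$ columns, and its summand has degree $|\lambda|$.
\end{pro}

\begin{rem}
Let all $n_a$ be equal to $n$. For $(\ell,n)=(4,2)$, $(6,2)$ and $(6,3)$, the $M_i$ have Frobenius-Perron dimension $2$, $3$ and $4$, and $\NA(M)$ has dimension
\[8^{\theta(\theta+1)/2},\qquad 36^{\theta(\theta+1)/2},\qquad 72^{\theta(\theta+1)/2},\]
respectively. These tuples generate integral fusion categories, so they occur over semisimple quasi-Hopf algebras \cite[Thm.\,8.33]{ENO}. We do not decide which of the categories have a fiber functor.
\end{rem}

\section{Factorization of the braidings}\label{sec:dec}

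In Sections~\ref{sec:dec}--\ref{sec:E} we assume that $\cC$ is ribbon, has property (S), and is generated by a braid-indecomposable tuple $M$ of rank $\theta\ge5$ with finite Nichols algebra.

\subsection{Frames}
A \textbf{frame} is one of the following families $(\ep_i)_{i\in I}$.
\begin{itemize}
\item In type $A_\theta$ it is the standard family, with $I=\{1,\dots,\theta+1\}$.
\item In type $D_\theta^K$ it is the standard basis, with arbitrary signs.
\item In type $B_\theta$ it is the standard basis, with arbitrary signs, together with $\ep_0=0$. The index $0$ is used only in this type.
\item In the sporadic types, write the roots of the chain $A_{r-1}\subset E_r$ as $f_s-f_t$, in such a way that the roots with coefficient one at $\alpha_2$ are the sums of three distinct $f_s$. The set $J$ divides $f_1,\dots,f_r$ into $\theta$ blocks. Then $I$ is the set of blocks, and $\ep_i$ is the common image of the $f_s$ in block $i$.
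\end{itemize}
In each case $|I|\ge5$. Fix a frame and put $V_{ij}=V_{\ep_i-\ep_j}$. The letters $i,j,k,l$ denote distinct elements of $I$.

\begin{lem}\label{lem:frame}
\begin{enumerate}
\item $V_{ij}$ centralizes $V_{kl}$.
\item $V_{ik}$ is a subobject of $V_{ij}\ot V_{jk}$. If $j\neq0$, it is the image of $1-t$.
\item A simple subobject of $E(V_{ij})$ which centralizes all objects $V_{ab}$ of the frame is $\one$.
\end{enumerate}
\end{lem}

\begin{proof}
Claims (1), and (2) for $j\ne0$, follow from Proposition~\ref{pro:roots}(3) for a suitable base. The case $j=0$ follows by duality. In types $A$ and $B$ the $V_{ab}$ generate $\cC$, and (3) is (S). In the other types order $I$ with $i,j$ first. The simple roots of this order, together with one more root $\beta$, form a base. The root $\beta$ involves at most the last three indices. Hence $\beta+\ep_i-\ep_j\notin\Delta$, and $V_\beta$ centralizes $E(V_{ij})$. The objects of a base generate $\cC$, so (S) applies again.
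\end{proof}

By (2), an object which centralizes $V_{ab}$ for all edges $ab$ of a connected graph does so for all pairs of vertices of that graph. We use this without further mention. Let $\cE_i$ be the category of objects which centralize all $V_{ab}$ with $a,b\ne i$.

\begin{pro}\label{pro:blocks}
There are algebras $A_i,B_i\in\cE_i$, with actions of $A_i$ on all $V_{ij}$ and of $B_i$ on all $V_{ji}$, such that the following hold.
\begin{enumerate}
\item $E(V_{ij})=A_i\ot B_j$ as algebras.
\item The objects $V_{ij}\ot V_{kl}$ and $V_{il}\ot V_{kj}$ are simple and isomorphic. The isomorphism respects the actions of $A_i$, $A_k$, $B_j$ and $B_l$.
\item All morphisms between $V_{ij}\ot V_{jk}$ and $V_{ik}$ are $A_i$-linear and $B_k$-linear.
\item $\End(V_{ij}\ot V_{ik})=\Hom(\one,A_i\ot A_i)$.
\end{enumerate}
\end{pro}

\begin{proof}
A common simple subobject of $E(V_{ij})$ and $E(V_{kl})$ centralizes $V_{ab}$ whenever $a,b\notin\{i,j\}$ or $a,b\notin\{k,l\}$. Since $|I|\ge5$, it is $\one$ by Lemma~\ref{lem:frame}(3). Thus $V_{ij}\ot V_{kl}$ is simple. The space
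\begin{equation}\label{eq:hom}
\Hom(V_{ij}\ot V_{kl},V_{il}\ot V_{kj})\simeq\Hom(V_{ij}\ot V_{jk}\ot V_{kl},V_{il})
\end{equation}
is non-zero by Lemma~\ref{lem:frame}(2). So it is spanned by an isomorphism, which induces an algebra isomorphism
\[\psi\colon E(V_{ij})\ot E(V_{kl})\to E(V_{il})\ot E(V_{kj}).\]

Let $A_i^j$ and $B_j^i$ be the largest subobjects of $E(V_{ij})$ which lie in $\cE_i$ and $\cE_j$, respectively. They are subalgebras. Suppose that $T\subseteq E(V_{kl})$ is simple and that $E(V_{ij})\ot T$ has a non-zero subobject in $\cE_i$. Then $T$ centralizes the $V_{ab}$ with $a,b\notin\{i,j\}$, so $T=\one$ as before. Hence $A_i^j\ot\one$ is the largest subobject of the source of $\psi$ which lies in $\cE_i$. The same reasoning applies to the target, and to $j$. Therefore
\[\psi(A_i^j\ot\one)=A_i^l\ot\one,\qquad\psi(B_j^i\ot\one)=\one\ot B_j^k.\]
Next let $T\subseteq E(V_{ij})$, $T'\subseteq E(V_{il})$ and $T''\subseteq E(V_{kj})$ be simple with $T\subseteq T'\ot T''$. Let $m$ be a fifth index. Both $T$ and $T''$ centralize $V_{lm}$, hence so does $T'$. As $T'$ also centralizes the $V_{ab}$ with $a,b\notin\{i,l\}$, it lies in $\cE_i$. Likewise $T''\in\cE_j$. So $\psi$ maps $E(V_{ij})\ot\one$ into, and hence onto, $A_i^l\ot B_j^k$. This proves $E(V_{ij})=A_i^j\ot B_j^i$.

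Since \eqref{eq:hom} is one-dimensional, $\Hom(V_{ij}\ot V_{jl},V_{il})$ is spanned by an epimorphism $\mu_{ijl}$. Moreover, \eqref{eq:hom} is spanned by $\mu_{ijl}(1\ot\mu_{jkl})$, and also by $\mu_{ikl}(\mu_{ijk}\ot1)$. The identification in \eqref{eq:hom} does not affect the first tensor factors. So the first description shows that $\mu_{ijl}$ is linear with respect to $\psi\colon A_i^j\to A_i^l$. This determines the isomorphism $A_i^j\to A_i^l$ independently of $k$. The second description shows that these isomorphisms are compatible with composition, and they are clearly compatible with inversion. We use them to identify all $A_i^j$ with one algebra $A_i$. A morphism $V_{il}\to V_{ij}\ot V_{jl}$ comes from a multiple of $\mu_{ilj}$ by duality in the last factor, so it is $A_i$-linear too. Exchanging the roles of $V_{ab}$ and $V_{ba}$ gives the algebras $B_j$. This proves (1)--(3).

Finally, $\End(V_{ij}\ot V_{ik})=\Hom(\one,A_i\ot A_i\ot B_j\ot B_k)$. A simple subobject of $B_j$ which contributes to this space centralizes $V_{lj}$, because $A_i$ and $B_k$ do. It lies in $\cE_j$, so it is $\one$. The same holds for $B_k$, and (4) follows.
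\end{proof}

\subsection{Systems}

\begin{defn}
A \textbf{system} is a connected simple graph with an algebra $A_a$ for each vertex and a simple object $F_{ab}$ for each edge, such that $E(F_{ab})=A_a\ot A_b$, and such that $A_a$ centralizes the algebras of the other vertices and the objects of the edges not containing $a$.
\end{defn}

A partition $I=I_+\cup I_-$ of a frame gives a bipartite system with the algebras $A_i$, $B_j$ and the objects $V_{ij}$, where $i\in I_+$ and $j\in I_-$.

In a system let $R_m^a=\Hom(\one,A_a^{\ot m})$. Consider a tensor product of edge objects in which $m_a$ factors contain the vertex $a$. By (E1), the algebra $\bigotimes_aR^a_{m_a}$ acts faithfully on it. The morphism $\nu$ for $F_{ab}$ is the tensor product of its restrictions to $A_a$ and $A_b$. Hence $\pt$ and $\tau$ are defined on each tower $(R_m^a)_m$, and on $\bigotimes_aR^a_{m_a}$ they are computed factor by factor. Note that $R_1^a=\C$.

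\begin{lem}\label{lem:g}
There are invertible elements $g_a\in R_2^a$ such that for all edges $F,F'$
\[c_{F,F'}=\tilde c_{F,F'}\prod_{a\in F\cap F'}g_a,\]
where $\tilde c_{F,F'}$ respects the actions of all $A_a^{\ot m_a}$. The morphisms $\tilde c_{F,F}$ and $\sigma(F,F')=\tilde c_{F',F}\tilde c_{F,F'}$ are scalars. The copies $g_{a,1},\dots,g_{a,m-1}$ of $g_a$ in $R_m^a$ satisfy the braid relations.
\end{lem}

\begin{proof}
Let $F=F_{ab}$. The pairing $\nu\circ\mathrm{mult}$ on $E(F)$ is non-degenerate, and it is the tensor product of pairings on $A_a$ and $A_b$. So $A_a$ is a Frobenius algebra. Its copairing $\kappa_a\in R_2^a$ satisfies $a_1\kappa_a=\kappa_aa_2$. By (E2) and (E3), $\kappa_a\kappa_bc_{F,F}$ is a scalar, and it is non-zero. Put $g_a=\kappa_a^{-1}$. Then $g_aa_1=a_2g_a$, and $\tilde c_{F,F}$ is a scalar.

For disjoint edges the claim is (E2). Let $F\cap F'=\{a\}$, and write $c=c_{F,F'}$ and $g=g_a$. By (E2), $cg^{-1}$ respects $a_2$ and the actions of the two other algebras. By naturality, $c^{-1}a_1c$ is the action of $A_a$ on the second factor by means of $c_{F,A_a}^{-1}$. It is given by a morphism $A_a\to E(F)\ot A_a$ which does not depend on $F'$. If $F'$ is replaced by $F$, then $E(F)\ot A_a$ acts faithfully, and the first paragraph shows that this morphism is $g^{-1}a_1g$. Hence $c^{-1}a_1c=g^{-1}a_1g$ in general, and $cg^{-1}$ respects $a_1$.

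Now $\sigma(F,F')$ is a scalar by (E3). Finally, conjugation by $c_1c_2$ on $F^{\ot3}$ takes $g_{a,1}$ to $g_{a,2}$, and on $R_3^a$ it agrees with conjugation by $g_{a,1}g_{a,2}$.
\end{proof}

The $g_a$ may be rescaled. We call the system \textbf{normalized} if all $\sigma(F,F')$ and all $\tilde c_{F,F}$ are $1$. The $\tilde c$ commute with the $g_a$, so they satisfy the braid relations. In a normalized system they therefore define an action of permutations, in which the color-preserving ones act trivially. Consequently a colored braid $\beta$ from a word in the edges to itself acts as
\begin{equation}\label{eq:factor}
\textstyle\bigotimes_a\beta_a\in\bigotimes_aR^a_{m_a},
\end{equation}
where $\beta_a$ is the braid formed by the strands whose color contains $a$, evaluated at the $g_{a,k}$.

\subsection{The Hecke relation}
In a frame we write $g_i$ and $g_j'$ for the elements attached to $A_i$ and $B_j$.

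\begin{pro}\label{pro:hecke}
The elements $g_i,g_j'$ can be rescaled so that all $\sigma(F,F')$ are $1$ and so that, for one scalar $z\ne0$ and all distinct $i,j\ne0$,
\begin{equation}\label{eq:hecke}
g_i-g_i^{-1}=z,\qquad g_j'-g_j'^{-1}=z,\qquad c_{V_{ij},V_{ij}}=g_ig_j'.
\end{equation}
In type $B$, fix $j\neq0$ and choose the sign of $g_0$ so that $c_{V_{0j},V_{0j}}=g_0g_j'$. Then the map $\varphi_2$ of the pair $(V_{0j},V_{jl})$ is $1+zg_0-g_0^2$ on $V_{0j}\ot V_{0l}$.
\end{pro}

\begin{proof}
Let $V=V_{ij}$. Comparing the monodromies of $V$ with the two sides of $V_{ik}\ot V_{lj}\simeq V\ot V_{lk}$, and using Proposition~\ref{pro:blocks}(2), we get
\[\sigma(V,V_{ik})\,\sigma(V,V_{lj})=\sigma(V,V).\]
Since $|I|\ge5$, the scalar $\sigma(V_{ij},V_{ik})$ is independent of $k$. By symmetry it is independent of $j$. We rescale $g_i$ to make it $1$, and treat $g_j'$ in the same way. Then $\tilde c_{V,V}=\pm1$. The $g_i$ and $g'_j$ are now fixed up to sign.

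Let $i\ne0$ and $V'=V_{ik}$. Consider
\[h=c_{V,V'}-c_{V',V}^{-1}=\tilde c_{V,V'}(g_i-g_i^{-1}).\]
Under duality $h$ corresponds to $c_{V,V'^*}^{-1}-c_{V'^*,V}$, whose image is $V_{kj}$ by Lemma~\ref{lem:frame}(2). So $h\ne0$, and $h=(1\ot v)(u\ot1)$ with $u\colon V\to V'\ot V_{kj}$ and $v\colon V_{kj}\ot V'\to V$. Since $u$ is $A_i$-linear, $ha_1=a_1h$. Hence $g_i-g_i^{-1}$ commutes with the action of $A_i\ot B_j=E(V)$. By (E3) it is a scalar $z_i\neq0$. Similarly $g_j'-g_j'^{-1}=z_j'\neq0$ for $j\neq0$.

Now let $j\ne0$, with $i$ arbitrary. Choose the sign of $g_i$ so that $c_{V,V}=g_ig_j'$. Put $W=V_{jl}$, $X=V_{il}$ and $\eta_\pm=\tau(g_j'^{\pm1})$, so that $\eta_+-\eta_-=z_j'$. We have $t_{V,W}=1+(\lambda-1)P$ for a scalar $\lambda$ and an idempotent $P$ with image $X$. Let $p=\tau(P)$. As $t_{V,W^*}=g_j'^2$, equation \eqref{eq:dim} gives
\[(\lambda-1)p=-z_j'\eta_-,\qquad(\lambda^{-1}-1)p=z_j'\eta_+.\]
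Comparing the sum and the product of these equations, we obtain
\begin{equation}\label{eq:p}
\eta_+\eta_-=p=\frac{d(X)}{d(V)d(W)}.
\end{equation}
By \eqref{eq:phi} and Proposition~\ref{pro:blocks}(3),
\[\varphi_2=1-g_i^2+g_iy,\qquad y=(1\ot\pi_1)(g_j'\ot1)(1\ot\iota_1).\]
The element $y$ lies in $\Hom(\one,B_j\ot E(V_{il}))$. This space is $\C$, because $V_{kj}\ot V_{il}$ is simple. Moreover,
\[\tr y=d(V)\,\eta_+\tr(1-t_{V,W})=d(V)^2d(W)\,z_j'\eta_+\eta_-.\]
Thus $y=z_j'$ by \eqref{eq:p}, and $\varphi_2=1+z_j'g_i-g_i^2$. If $i\ne0$, then $\varphi_2=0$ by Proposition~\ref{pro:roots}(3), so $z_i=z_j'$.

It follows that all $z_i$ and $z_j'$ agree up to sign. Choose the signs of the $g_i,g_j'$ so that they all equal one number $z$. Then $c_{V,V}=-g_ig_j'$ would imply $z=-z$. This proves \eqref{eq:hecke}.
\end{proof}

Write $z=q-q^{-1}$. Since $g_i^2$ is a monodromy, $q$ is a root of unity, and $q^2$ has order $\ell\ge2$. We are still free to replace $q$ by $-q^{-1}$, and to change the signs of $q$ and of all $g_i,g_j'$ simultaneously.

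\section{Hecke and BMW towers}\label{sec:tow}

Consider a normalized system with one edge $V$. Thus $E(V)=A\ot B$ and $c_{V,V}=gg'$, where $B=\one$ is allowed. Let $R_m=\Hom(\one,A^{\ot m})$, and let $H_m$ be the subalgebra generated by the copies $g_1,\dots,g_{m-1}$ of $g$. The trace $\tau$ is non-degenerate on $R_m$, since $A^{\ot m}$ is a Frobenius algebra. It vanishes on nilpotent elements. So $R_m$ is semisimple, and its minimal idempotents have non-zero trace.

Godfard's theorem \cite{God} states that the pure braid group representations attached to a complex braided fusion category are semisimple. Hence so is the representation of the braid group on $\End(V^{\ot m})$ by left multiplication. It contains $H_m\ot H_m'$, where $H_m'$ is defined by $g'$. The unipotent radical of the Zariski closure of the braid group in $GL(H_m)\times GL(H'_m)$ acts trivially on this tensor product, and hence on each factor. We conclude that \emph{$H_m$ is semisimple}.

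\begin{lem}\label{lem:H}
Assume that $g-g^{-1}=z$. Then $\tau(g)=q^n/[n]$ for some $1\le n<\ell$, and $\tau$ is non-degenerate on all $H_m$. The non-zero eigenprojections of $g$ are minimal idempotents of $R_2$.
\end{lem}

\begin{proof}
The antisymmetrizers $\Lambda_1=1$, $\Lambda_{k+1}=\Lambda_k(q^k-[k]g_k)\Lambda_k/[k+1]$ are defined up to $\Lambda_{\ell-1}$. The next numerator has square zero, and hence trace zero. So $q^n-[n]\tau(g)=0$ for some $1\le n<\ell$.

Let $x_1=1$ and $x_{m+1}=g_mx_mg_m$, and define $x'_m$ in the same way from $g'$. Then $x_m\ot x_m'=t_{V^{\ot(m-1)},V}$. So $x_m$ is diagonalizable and commutes with $R_{m-1}$. We show by induction that every joint eigenprojection $P\neq0$ of $x_1,\dots,x_m$ is minimal in $R_m$. Let $P'\geq P$ be the joint eigenprojection of $x_1,\dots,x_{m-1}$, let $x_mP=sP$, and let $h\le P$ be a minimal idempotent of $R_m$. From $x_{m+1}g_m-g_mx_m=zx_{m+1}$ we get
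\[(x_{m+1}-s)Pg_mP=zx_{m+1}P.\]
Hence $Pg_m^{\pm1}P\in\C[x_{m+1}]P$, and these elements commute with $h$. Thus $Pg_mhg_m^{-1}P\in hR_{m+1}$. By the second Reidemeister move and the minimality of $P'$,
\[\pt(g_mhg_m^{-1})=\pt(c_mhc_m^{-1})=\pt(h)=\frac{\tau(h)}{\tau(P')}P'.\]
As $\tau(h)\ne0$, it follows that $P\in hR_m$. So $P=h$.

The case $m=2$ gives the last claim. The joint eigenprojections lie in $H_m$, are minimal, have non-zero trace and add up to $1$. So $\tau$ is non-zero on each simple factor of $H_m$.
\end{proof}

Thus $\tau$ is the Markov trace of the vector representation of quantum $\mathfrak{gl}(n)$, or equally of its dual.

Now define $e$ by $g-g^{-1}=z(1-e)$. We say that $g$ satisfies the \textbf{BMW relations} with parameter $\rho$ if $e\ne0$ and
\begin{equation}\label{eq:BMW}
ge=\rho^{-1}e,\qquad e_2g_1^{\pm1}e_2=\rho^{\pm1}e_2.
\end{equation}
Then $e^2=\delta e$ with $\delta=1+(\rho-\rho^{-1})/z$, and $\delta\ne0$ since $H_2$ is semisimple. The algebra $H_m$ is a quotient of the BMW algebra, which is the Kauffman skein algebra of $(m,m)$-tangles \cite{MW}. Taking traces in \eqref{eq:BMW} gives $\tau(g^{\pm1})=\rho^{\pm1}/\delta$ and $\tau(e)=1/\delta$. So $\tau$ is the Kauffman trace.

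\begin{lem}\label{lem:BMW}
Assume that $g$ satisfies the BMW relations. Then $\rho\in\pm q^\Z$, and $\tau$ is non-degenerate on all $H_m$.
\end{lem}

\begin{proof}
Suppose that $\rho\notin\pm q^\Z$. The symmetrizers of the BMW algebra satisfy $S_1=1$ and
\[S_{k+1}=\frac{S_kQ_kS_k}{[k+1]},\qquad Q_k=q^{-k}+[k]g_k+\frac{z[k]}{1-\rho q^{2k-1}}\,e_k,\]
see \cite{HSc} and \cite[Lemma 7.6]{TW}. They are defined up to $S_{\ell-1}$, and the next numerator has square zero. So $\tau(Q_k)=0$ for some $k$. This contradicts
\[\delta\,\tau(Q_k)=\frac{(\rho q^{k-1}-\rho^{-1}q^{1-k})(\rho q^{2k+1}-1)}{qz(\rho q^{2k-1}-1)}.\]

Let $P\in H_m$ be a central idempotent with $\tau(PH_m)=0$. Let $C\in H_{2m}$ be the tangle consisting of $m$ nested caps and $m$ nested cups, and let $u=PCP$. Every closed diagram containing $P$ has value zero, so $uH_{2m}u=0$. By semisimplicity $u=0$. Hence $P=\delta^m\pt^m(u)=0$.
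\end{proof}

After a simultaneous change of signs we may assume that $q^\ell=-1$. Then $\rho=q^{n_0-1}$ for some $n_0\ge3$, and $\tau$ is the Markov trace of the vector representation $Y$ of quantum $\mathfrak{so}(n_0)$, see \cite{W90}.

\begin{pro}\label{pro:functor}
Consider a normalized system with at least two edges. Assume that $g_a-g_a^{-1}=z$ for all $a$, except that one leaf may satisfy the BMW relations instead. Let $U_a$ be the vector representation attached to $a$ by the preceding lemmas.
\begin{enumerate}
\item The tangles from a word in the edges to itself span $\bigotimes_aH^a_{m_a}$.
\item For suitable signs in the dualities of the $F_{ab}$, a combination of tangles vanishes on the $F_{ab}$ if and only if it is negligible for the $U_aU_b$.
\end{enumerate}
\end{pro}

\begin{proof}
By Alexander's argument, a tangle from a word without duals to itself is a partial closure of a colored braid. In Hecke and BMW algebras $\pt$ maps $H_{m+1}$ to $H_m$, by rules which depend only on the parameters. By \eqref{eq:factor} the tangle therefore acts as an element of $\bigotimes_aH^a_{m_a}$. By \eqref{eq:dim} we can choose the signs so that $d(F_{ab})=d(U_a)d(U_b)$. Then this element is given by the same expression as for the $U_aU_b$, and it has the same trace.

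Let $F\ne F'$ be edges at $a$. On $F\ot F'$ we have $g_a=(t-1)/z$. On $F\ot F\ot F'$ we have $g_{a,1}=g_{a,2}c_1g_{a,2}c_1^{-1}g_{a,2}^{-1}$, and a partial trace expresses $g_a$ on $F\ot F$ by tangles. At a leaf $a$ of $F=F_{ab}$ use $g_a=c_{F,F}g_b^{-1}$. So all $g_a$ and all $\tilde c$ are combinations of tangles, which gives (1). The trace is non-degenerate on $\bigotimes_aH^a_{m_a}$ by the two lemmas. This proves (2) for the tangles in (1). All other tangles are brought to this form by bending end points and composing with braids.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: The cases $A$ and $B$}\label{sec:AB}

Let $\Delta$ be of type $A_\theta$. Divide $I$ into even and odd indices, and take the system whose graph is the path $1,\dots,\theta+1$. Its objects are alternately the $V_{i,i+1}$ and their duals. It is normalized by Proposition~\ref{pro:hecke}. Apply Proposition~\ref{pro:functor}, with $U_a^*$ in place of $U_a$ for $a\in I_-$. It shows that $(V_{i,i+1})_i$ has the skeleton in the first row of Table~\ref{tab}.

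For type $B_\theta$ take the path $1,\dots,\theta,0$ with $0\in I_+$. The same argument gives the second row, once we have the following lemma.

\begin{lem}
In type $B_\theta$ the element $g=g_0$ satisfies the BMW relations.
\end{lem}

\begin{proof}
Let $j=\theta$, $V=V_{0j}$ and $X=V_{0l}$. In this proof $g_1,g_2$ are the copies of $g$ in $R_3^0$. By Proposition~\ref{pro:hecke} we have $\varphi_2=zge$ on $V\ot X$. So the image of $e$ is the simple object $F=V_{-\ep_j-\ep_l}$. Therefore $ge=\rho^{-1}e$ for some $\rho$. Also $e^2=\delta e$ with $\delta\ne0$, since $g^2=t_{V,X}$ is diagonalizable.

Both $F$ and $V_{0k}$ belong to the frame in which the sign of $\ep_l$ is changed. So they centralize each other, and $V_{0k}\ot F$ is simple. On $V_{0k}\ot V\ot X$ these two facts give
\begin{equation}\label{eq:two}
g_1g_2^2g_1e_2=e_2,\qquad e_2g_1^{\pm1}e_2=\delta\,\tau(g^{\pm1})\,e_2,
\end{equation}
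where the scalar is found by taking traces.

By the first equation, the monodromy of $V$ with $F\subseteq V\ot X$ is induced by $g_j'^2$ alone. Its normalized trace is $1+z\eta$, where $\eta=\tau(g_j')$, and $\eta\ne0$ by \eqref{eq:p}. Moreover $\tr\varphi_2=z\rho^{-1}\delta\,d(F)$. In type $B$ we have $\varphi_3=0$, and the trace of \eqref{eq:phi} reads
\[0=-z\eta\,d(V)d(F)+d(V)\,\tau(g)\eta\cdot z\rho^{-1}\delta\,d(F).\]
Thus $\delta\tau(g)=\rho$. Finally, multiply $g_2g_1e_2=g_2^{-1}g_1^{-1}e_2$ by $e_2$ on the left. By \eqref{eq:two} this gives $\rho^{-1}\tau(g)=\rho\,\tau(g^{-1})$, so $\delta\tau(g^{-1})=\rho^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: The cases $C$ and $D$}\label{sec:D}

Let $\Delta=D_\theta^K$ with standard basis $(\ep_a)$. Put $F_{ab}=V_{\ep_a+\ep_b}$ and $V_{ab}=V_{\ep_a-\ep_b}$.

\begin{lem}
The $F_{ab}$ form a normalized system on the complete graph, with $g_a-g_a^{-1}=z$ for all $a$.
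\end{lem}

\begin{proof}
Take a frame containing $\ep_a$ and $-\ep_b$. There $A_a$ is the largest subobject of $E(F_{ab})$ which centralizes $V_{\ep_b\pm\ep_c}$, for any third index $c$, with a sign depending on the frame. The sign is irrelevant, because
\[V_{\ep_b\mp\ep_c}\subseteq V_{\ep_b\pm\ep_c}\ot V_{\mp\ep_c+\ep_d}\ot V_{\mp\ep_c-\ep_d}\]
and the last two factors centralize $F_{ab}$. So the decomposition $E(F_{ab})=A_a\ot A_b$ is independent of the frame. The same is true for the identification of the copies of $A_a$ in $E(F_{ab})$ and $E(F_{ac})$, since it is determined by the morphism $F_{ab}\ot V_{cb}\to F_{ac}$. All $F_{ab}$ with a fixed $a$ lie in one frame. So we obtain a system, and Proposition~\ref{pro:hecke} fixes each $g_a$ up to sign. The same proposition, for frames containing $F_{ab}$, $F_{ac}$ and $F_{db}$, gives the remaining claims.
\end{proof}

Consider the subsystem with the edges $F_{1a}$, $2\le a\le\theta$, and $F_{23}$. Their degrees form a basis of the root lattice. Let $\cS$ be the full tensor subcategory of $\cS_{n_1}\boxtimes\cdots\boxtimes\cS_{n_\theta}$ generated by the corresponding $U_aU_b$. By quantum Schur-Weyl duality \cite{DPS}, the algebra $\End(U_a^{\ot m})$ in $\cS_{n_a}$ is the Hecke algebra modulo the radical of its trace. There are no morphisms between objects of different degrees. So Proposition~\ref{pro:functor} gives a faithful braided tensor functor
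\[\Phi\colon\cS\to\cC.\]
It sends $U_aU_b$ to $F_{ab}$ and $U_aU_b^*$ to $V_{ab}$ for all $a\ne b$. Indeed, on both sides these objects arise from the generators by repeatedly taking duals and images of $1-t$.

A combination of tangles which is negligible for a tuple in $\cS$ vanishes on it. To see this we may change the sign of $q$ and apply a Galois automorphism, so that $q=e^{\pi i/\ell}$. Then $\cS$ is unitary \cite{W88,W98}, and the span of the tangles is closed under adjoints. It therefore suffices to exhibit the objects of a base as the image under $\Phi$ of a tuple in Table~\ref{tab}.

\subsection{}
Let $K=\emptyset$, $a=\theta-1$ and $b=\theta$. Then $V_{12},\dots,V_{ab},F_{ab}$ are the objects of a base, and the last two centralize each other. Hence $g_a^2\boxtimes t_{U_b^*,U_b}=1$. So $g_a^2$ and $g_b^2$ are the same scalar, and by the Hecke relation so are $g_a$ and $g_b$. Choose $q$ to be this scalar. Then $n_a=n_b=1$, and we obtain the fourth row of Table~\ref{tab}.

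\subsection{}
Let $K\neq\emptyset$, say $\theta\in K$, and put $W=V_{2\ep_\theta}$. Then $V_{12},\dots,V_{\theta-1,\theta},W$ are the objects of a base. We have $F_{\theta1}\subseteq V_{1\theta}\ot W$ and $F_{\theta2}\subseteq V_{\theta1}\ot F_{12}$. So $V_{\theta1}$ occurs both in $W\ot F_{\theta1}^*$ and in $F_{\theta2}\ot F_{12}^*$, and there is a non-zero morphism
\[W\ot F_{12}\to F_{\theta1}\ot F_{\theta2}.\]
It has a non-zero component in some eigenspace of $g_\theta$. Choose $q$ so that the eigenvalue is $-q^{-1}$. The eigenspace is then $W'\ot F_{12}$ with $W'=\Phi(\Lambda^2U_\theta)$. It is simple by Proposition~\ref{pro:blocks}(4) and Lemma~\ref{lem:H}. In particular $W'$ is simple and $n_\theta\geq2$.

Now $W'^*\ot W$ and $E(F_{12})$ have a common simple subobject $T$. It centralizes all $V_{\pm\ep_a\pm\ep_b}$ with $a\neq b$ and $a,b\ne\theta$, because $W$ and $W'$ do. It centralizes $V_{3\theta}$, because $F_{12}$ does. By Lemma~\ref{lem:frame}(3), $T=\one$. Hence $W\simeq W'$, and we obtain the third row of Table~\ref{tab}.

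\section{Proof of Theorem \ref{thm:main}: The sporadic cases}\label{sec:E}

After reflections, we may assume that the entries of $M$ are indexed by the white vertices of $(E_r,J)$, with $J$ as in \eqref{eq:J}. The vertices $2,3,4$ are white. Let $s\ge5$ be the next white vertex. Let $m_a$ be the size of the block $a\in I$. The vertex $4$ separates the \emph{left} blocks, on the side of the vertex $3$, from the \emph{right} blocks. There are at least two right blocks.

\subsection{The skeleton}
Write $M_s=V_{hi}$, $M_4=V_{ij}$, $M_3=V_{jk}$ and $W=M_2$. The object $W$ centralizes $V_{hi}$ and $V_{jk}$. Hence it centralizes $A_i$ and $B_j$, and so $E(V_{ij})$. By (E3), $t_{V_{ij},W}$ is a scalar $\lambda\ne1$. Then also $t_{V_{hj},W}=\lambda$.

The roots $\alpha_s,\alpha_4,\alpha_2$ span a subsystem of type $A_3$. By Proposition~\ref{pro:roots}(3), the object of its highest root is $V_{hj}\ot W$, and this object centralizes $V_{ij}$. Therefore $g_j'^2=t_{V_{ij},V_{hj}}=\lambda^{-1}$. By the Hecke relation $g_j'$ is a scalar. We choose $q=g_j'$, so that $n_j=1$ and $\lambda=q^{-2}$.

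By \eqref{eq:phi}, the equation $(\ad W)^2(V_{ij})=0$ reads
\[(1+c_{W,W})(1-q^{-2}c_{W,W})=0.\]
So Lemma~\ref{lem:H} applies to $A=E(W)$ and $g=q^{-1}c_{W,W}$. It yields a number $1\le n_*<\ell$.

Let $(\Gamma,J')$ be obtained from $(E_r,J)$ by changing the size of each block $a$ from $m_a$ to $n_a$, and by attaching a tail of $n_*-1$ black vertices to the vertex $2$. The entries of $M$ other than $W$ are described by Proposition~\ref{pro:functor}, as in Section~\ref{sec:AB}. Their monodromies with $W$ are scalars, so the strands colored by $W$ can be separated from the rest. The modules $N_v$ of $(\Gamma,J',q)$ have the same scalars and the same Hecke data. Hence \emph{$M$ has the skeleton $(\Gamma,J',q)$}, and its tangles span the tensor products of the algebras $H_m^a$, $a\in I\cup\{*\}$.

\subsection{Finiteness of the diagram}
It remains to show that $\Gamma$ is of finite type. The image of a weight modulo the black simple roots will be called its restriction.

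\begin{lem}\label{lem:survive}
Let $P\supseteq J'$ be a subdiagram of $\Gamma$ of finite type, and let $v\notin P$. Assume that $Z=(\ad\fu_P)(x_v)$ is minuscule. Then the restriction of every weight of $Z$ lies in $\Delta$.
\end{lem}

\begin{proof}
Let $Z_\gamma\neq0$ be the sum of the weight spaces with restriction $\gamma$. It is the image of a combination $x$ of braids. This combination acts on the sum $T$ of all products $N_{i_1}\ot\cdots\ot N_{i_k}\ot N_v$ of degree $\gamma$. It factors as $T\to Z_\gamma\to T$. The first map is composed of the surjections $\bigoplus_iN_i\ot Z_{\gamma'-\alpha_i}\to Z_{\gamma'}$ given by the action. The second is composed of the injections in the opposite direction given by the coaction.

Each $Z_{\gamma'}$ is a sum of outer products of exterior powers of the $U_a$, twisted by characters. Each $N_i$ is such a product of modules $U_a$ and $U_a^*$. Since $n_a<\ell$, the Weyl factors of $U_a\ot\Lambda^kU_a$ and $U_a^*\ot\Lambda^kU_a$ have highest weights in the closed fundamental alcove. So these modules are semisimple, and their summands remain simple over the small quantum group. Hence all the above maps split. The simple summands of $Z_\gamma$ have non-zero dimension, so $x$ is not a negligible morphism of modules. By Schur-Weyl duality and the preceding subsection, $x$ does not vanish on $M$. Now Proposition~\ref{pro:roots}(3) gives $\gamma\in\Delta$.
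\end{proof}

We apply the lemma to exterior powers and to a half-spin module. The weights of an exterior power arise from the lowest one by moving particles across the vertex adjacent to $v$. The only constraint is that block $a$ gives or receives at most $n_a$ of them. The number of particles given or received by a block is the difference of the coefficients at the white vertices bounding it, where a missing vertex counts as zero. So it is read off from the restriction by the same rule in $\Gamma$ and in $E_r$. By the lemma the restriction comes from a root of $E_r$, and hence this number is at most $m_a$. For the tail at the vertex $2$ we have $m_*=1$.

First let $v=3$, and let $P$ consist of $J'$ and the white vertices other than $1$ and $3$. If $n_*\ge2$, two particles can move from the block $*$ to the right blocks. This is impossible, so $n_*=1$.

Next let $v=2$ and $P=\Gamma\setminus\{2\}$. Suppose that $1\notin J$. Then the three left blocks have $m_a=1$. The right blocks can receive two particles, so $n_a=1$ for each left block. Now take $v=1$ and $P=\Gamma\setminus\{1\}$. Then $P$ is of type $D$, and $Z$ is a half-spin module. Its weights arise from the lowest one by changing an even number of signs. The coordinates consist of the right blocks and two further ones. So all $n_a$ signs of a right block can be changed at once. The number of changed signs in a right block is read off by the same rule as above, and thus $n_a\le m_a$. Hence $\Gamma$ is a subdiagram of $E_r$.

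Finally suppose that $J=\{1,6,8\}$, and take $v=2$ again. The left blocks are $j$ and $k$, with $m_j=n_j=1$ and $m_k=2$. The right blocks have $m_a=1,2,2$. They can receive three particles, so $n_k\le2$. If $n_k=1$, then $\Gamma$ is of type $D$. If $n_k=2$, then three particles are available, so $n_a\le m_a$ for each right block. Again $\Gamma$ is a subdiagram of $E_8$.

\section{Proof of Theorem \ref{thm:main}: The classification}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(2)$\Rightarrow$(1). If $\Gamma$ is of finite type, then $\fu_\Gamma$ is a Nichols algebra of finite Cartan type, and its diagonal entries are roots of unity different from $1$. So it is finite-dimensional \cite{H06}. By \eqref{eq:parabolic}, the braided symmetrizers of large degree vanish on $N$. They are therefore negligible, and vanish on every tuple with this skeleton. Finiteness is preserved by reflections because of \eqref{eq:refl}.

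(1)$\Rightarrow$(2). We may assume that $M$ generates $\cC$. As $M$ is split, its entries remain simple in $\cC_G$. Lift them to the sphericalization of $\cC_G$, see \cite{ENO}, and pass to the subcategory generated by the lifts. This category is ribbon. It has property (S), since the forgetful functor preserves simple objects. Both functors are faithful and braided, and the spaces $\Hom(M_i,M_i^{**})$ are one-dimensional in all three categories. So the same relations between tangles hold in all three, and we may make the assumptions of Section~\ref{sec:dec}. By Theorem~\ref{thm:CH}, one of Sections~\ref{sec:AB}--\ref{sec:E} applies. It shows that the objects of some base have a skeleton as in Table~\ref{tab}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Hopf}]
Let $M'$ be a component of the unfolding. Reflections preserve the property of consisting of invertible objects, so we may assume that $M'$ has the skeleton constructed above. The category $\cC_G$ is integral, and hence has a ribbon structure in which all dimensions are positive integers \cite{ENO}. The numbers $[n_a]^2$, $a\neq0$, are rational by \eqref{eq:p} and \eqref{eq:dim}, so they are integers.

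Suppose that some $[n]^2$ is an integer greater than $1$. Then $|1-\zeta^n|^2\ge2|1-\zeta|^2$ for all primitive $\ell$-th roots of unity $\zeta$. So none of them has negative real part, and $\ell\in\{4,6\}$.

Assume that $\ell\notin\{4,6\}$. Then all $M_i'$ have dimension one, except possibly for the last one in type $B$, whose dimension is $\pm\delta$. Here $\delta=1+[n_0-1]$ is a non-zero integer, so $\delta\in\{1,2\}$. If $\delta=2$, then $\rho\in\{q,-q^{-1}\}$, and we may assume that $\rho=q$. Then $\tau$ is the trace of the vector representation $Y$ of $\mathfrak{so}(2)$. The eigenspace of $g$ for $-q^{-1}$ in $Y\ot Y\simeq Y\ot Y^*$ is transparent, has non-zero dimension, and does not contain the image of $e$. It yields a transparent subobject of $E(M'_\theta)$ other than $\one$, contrary to (S). So all $M_i'$ are invertible.

If $H$ is a Hopf algebra, the orders of all monodromies divide $(\dim H)^3$ by \cite{EG}. So $\ell$ is odd if $\dim H$ is odd.
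\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:dim}]
By \eqref{eq:phi} and the computation in Proposition~\ref{pro:hecke}, the reflection $R_a$ interchanges $U_a$ and $U_{a+1}$. So $\Delta=A_\theta$ with root objects $U_aU_b^*$, and Proposition~\ref{pro:roots}(2) gives the first claim.

In $\cS_n$ one has $U^{\ot k}=\bigoplus_\lambda L_n^\lambda\ot D^\lambda$, where $D^\lambda$ is the simple Hecke module with label $\lambda$. The sum is over the partitions of $k$ with at most $n$ rows and $\lambda_1-\lambda_n\le\ell-n$, see \cite{W88,DPS}. The braided symmetrizer of $U_aU_b^*$ is $\sum_wg_w\ot g_w$. On $D^\lambda\ot D^\mu\simeq\Hom_\C(D^\mu,D^\lambda)$ it acts as $f\mapsto\sum_wg_wfg_{w^{-1}}$. By Higman's criterion, its image consists of the module maps which factor through a projective module. So the image is one-dimensional if $\lambda=\mu$ is an $\ell$-core, and zero otherwise. The numbers $\lambda_i+n-i$ lie in an interval of length less than $\ell$. Hence $\lambda$ is an $\ell$-core exactly when $\lambda_1\le\ell-n$. Applying this to $n=n_a$ and $n=n_b$ completes the proof.
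\end{proof}

\end{document}
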